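\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{The Product of Two Cubic Threefolds is not Ruled}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{them}[prop]{Theorem}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\nn}{\mathfrak{n}}

\begin{document}
\maketitle

\begin{abstract}
We prove that the product of any two smooth complex cubic threefolds is not ruled, and in particular not rational. Either factor may be replaced by a smooth quartic double solid.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ and $X'$ be smooth cubic threefolds over $\cc$. By the theorem of Clemens and Griffiths \cite{CG}, neither of them is rational. Our subject is the question whether $X\times X'$ can be rational.

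The intermediate Jacobian is of no help here, because in dimension six one may blow up a copy of $X$. If $X$ is very general, it has no decomposition of the diagonal \cite{EGS}, and so the product is irrational. But many smooth cubics do have such a decomposition \cite{V}.

The product formula for Gromov--Witten invariants \cite{B} suggests an answer for all $X$ and $X'$. The quantum connection of $X$ has a formal summand of rank $12$. Its odd part is $H^3(X)$, with exponent $0$. Its even part has exponents $-\frac56$ and $\frac56$, and quantum multiplication by $c_1$ maps the first line onto the second. By the product formula, $X\times X'$ carries the tensor product of two such summands. There it is the \emph{odd} part which has exponents $\pm\frac56$, linked by a nonzero nilpotent operator. If $X\times X'$ were rational, this summand would have to come from the center of a blow-up, a variety $S$ of dimension at most four. Once $H^1$ and its dual are discarded, the odd cohomology of a fourfold is $H^3\oplus H^5$, where the grading operator has eigenvalues $\pm\frac12$. So there appears to be no room for it.

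This is only a heuristic, since the exponents are computed at the irregular singular point and are not the eigenvalues of the grading operator. We shall replace it by a proof, which gives more. Recall that a \emph{del Pezzo threefold} of degree $3$, $2$ or $1$ is, respectively, a smooth cubic in $\pp^4$, a smooth quartic double solid, or a smooth sextic in $\pp(1,1,1,2,3)$. Let $X$ and $X'$ be del Pezzo threefolds of degrees $d,d'\le3$, with $\{d,d'\}\neq\{1,3\}$. Our result (Theorem~\ref{main}) is that
\begin{equation}\label{res}
\text{$X\times X'$ is not birational to $Z\times\pp^1$, for any variety $Z$.}
\end{equation}
The method does not reach the pair $\{1,3\}$ or products of three factors, and it says nothing about stable rationality.

The use of summands of the quantum connection as birational invariants is due to Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}, and rests on Iritani's blow-up formula \cite{I}. The closest earlier result is that of \cite{CCKKM}, where exponents are used to prove that $X\times\pp^1$ is irrational for a cubic threefold $X$. (See also \cite{CHL}.) In dimension four the centers are at most surfaces, and these are classified. For (\ref{res}) we have to control the quantum connection of an arbitrary fourfold. Products of birationally superrigid Fano varieties were treated, by quite different means, in \cite{Pu}.

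The control we need is given by Theorem~\ref{bound}, a bound on nilpotent quantum multiplication on the odd cohomology of any smooth projective variety. Its proof occupies most of the article. The idea of bounding nilpotence by $p$-curvature comes from \cite{Ch} and \cite{PS}, which treat monotone manifolds. Our centers are not monotone, and their invariants have denominators. We therefore pass to quantum $K$-theory, which is integral, and use its description at roots of unity due to Givental and Tonita \cite{GT}, \cite{G}. The difference operators involved are analogues of those in \cite{IMT}. For quasimaps, their $p$-th powers were studied in \cite{KS} and \cite{BL}.

In the last section we apply the product formula. It describes the quantum connection of $X\times X'$ only along a submanifold of the parameter space. We reach the generic point by the reconstruction method of Hertling and Manin \cite{HM}.

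\section{Odd Cohomology}

Let $S$ be a smooth complex projective variety of dimension $m$, and write $H^*(S,\qq)=H^+\oplus H^-$ for the decomposition by parity. The quantum connection at $\tau=\sum t_a\gamma_a$ is
\[\nabla_a=\partial_{t_a}+z^{-1}\gamma_a\star_\tau,\qquad
\nabla=z\partial_z+\mu-z^{-1}U.\]
Here $\mu=(k-m)/2$ on $H^k$, and $U$ is quantum multiplication by the Euler field $c_1(S)+\sum(1-\frac12\deg\gamma_a)t_a\gamma_a$. The usual fundamental solution $L_H=1+O(z^{-1})$ satisfies
\begin{equation}\label{fund}
\nabla_a=L_H^{-1}\,\partial_{t_a}\,L_H,\qquad
\nabla=L_H^{-1}\,(z\partial_z+\mu-z^{-1}c_1\cup)\,L_H .
\end{equation}
For $h\in H^1(S)$ we have $h\star_\tau=h\cup$, because rational curves are contracted by the Albanese map.

Let $\tau$ be even. The entries of $U$ then lie in the domain $\cO_S$ of series $\sum_\beta Q^\beta e^{\beta\cdot\tau}f_\beta(\tau)$, where the $f_\beta$ are polynomials and $\beta$ runs over effective classes modulo torsion. Embed $\cO_S$ in a field $F$ containing the eigenvalues of $U$. By the formal splitting lemma, $H^*(S)\otimes F[[z]]$ is in a unique way a direct sum of $z\nabla$-stable submodules lifting the generalized eigenspaces of $U$. We call these the \emph{factors} of $S$. A factor $M=M^+\oplus M^-$ has an eigenvalue $u$ and a nilpotent operator $N=U-u$ on $M/zM$. It is \emph{regular} if $\nabla+u/z$ preserves some lattice in $M[z^{-1}]$. The eigenvalues of the residue on such a lattice, taken modulo $\zz$, are the \emph{exponents}.

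\begin{them}\label{bound}
Let $M$ be a regular factor of $S$ and let $w\ge0$. Assume that $N^w\neq0$ on $M^-/zM^-$, and that $N^wh=0$ on $M/zM$ for all $h\in H^1(S)$. Then
\[w\le m-3.\]
If equality holds, then $(m-3)/2$ is an exponent of $M^-$.
\end{them}

We first make the odd classes even. Let $C$ be an elliptic curve, put $Y=S\times C$, and let $\iota$ be the involution of $Y$ given by $-1$ on $C$. The anti-invariant part of $H^+(Y)$ is
\[V=H^-(S)\otimes H^1(C).\]
The genus zero moduli spaces of $Y$ are those of $S$ multiplied by $C$. So at a parameter pulled back from $S$, the quantum connection on $V$ consists of two copies of the one on $H^-(S)$. From now on all operators act on $H^+(Y)$, and $\widetilde M$ denotes the even part of $M\otimes H^*(C)$.

Let $\cK$ be the topological $K$-group $K^0(Y)$ modulo torsion. We identify $\cK_\qq$ with $H^+(Y)$ by the Chern character. Choose a basis $\phi_1,\ldots,\phi_r$ of $K^0(S)$ modulo torsion. Let $\Lambda=\qq[[Q,s_1,\ldots,s_r]]$, with maximal ideal $\Lambda_+$ and Adams operations $Q^\beta\mapsto Q^{k\beta}$, $s_j\mapsto s_j^k$. Put $t=\sum s_j\phi_j$. Using the permutation-equivariant $K$-theoretic invariants of \cite{G}, define an operator $L=L(q)$ by
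\[\chi(L\phi\otimes\phi')=\chi(\phi\otimes\phi')+\sum_{n,\beta}Q^\beta
\Big\langle\phi,\frac{\phi'}{1-q\mathbb L},t,\ldots,t\Big\rangle^{S_n}_{0,2+n,\beta},\]
where $\mathbb L$ is the cotangent line. We have $L\equiv1$ modulo $\Lambda_+$. Each coefficient of $L$ is a rational function of $q$, with poles only at roots of unity. Its Taylor coefficients at $q=0$ preserve $\cK$, since the invariants are Euler characteristics and the pairing on $\cK$ is unimodular.

For an operator-valued function $G$ we write
\[\Psi_k(G)=\Psi^k\circ G(q^{k^2},Q^k,s^k)\circ(\Psi^k)^{-1},\]
where $\Psi^k$ is the Adams operation on $\cK_\qq$.

\begin{prop}[Givental]\label{adelic}
\emph{(i)} Put $z=-\log q$. The expansion of $L$ at $q=1$ is
\[L=\Delta\,L_H(\tau,z)\,R.\]
Here $R$ is an invertible power series in $z$ over $\Lambda$, and $\tau\in H^+(S)\otimes\Lambda$ has its constant term in $H^{\ge4}(S)$.

\emph{(ii)} At a root of unity $\zeta$ of order $k\ge2$ the expansion is
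\[L=\Delta_\zeta\,\Psi_k(L)\,R_\zeta,\]
where $\Delta_\zeta$ and $R_\zeta$ are invertible power series in $q-\zeta$ over $\Lambda\otimes\qq(\zeta)$.

The operators $\Delta$ and $\Delta_\zeta$ are multiplications by characteristic classes of $S$, depending on $q$ but not on $Q$ and $s$.
\end{prop}

\begin{proof}
This is the linearization of the adelic characterization of the permutation-equivariant $J$-function $\mathcal J$ (\cite{G}, Parts III, VIII and X, extending \cite{GT}). That theorem says two things. At $q=1$, the value $\mathcal J(t)$ lies on the cone of fake quantum $K$-theory, which by \cite{CoG} is $\Delta$ times the cohomological cone. If $\mathcal T$ is the tangent space at this point, then at $q=\zeta$ the value lies in the span of $\Delta_\zeta\Psi^k(\mathcal T)$. In \cite{G} the second statement is written in the local variable $q^k$, which $\Psi^k$ raises to its $k$-th power. This accounts for the exponent $k^2$ above.

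The space $\mathcal T$ is spanned over $\Lambda[[z]]$ by the columns of $\Delta L_H(\tau,z)$, for some $\tau$. As $\mathcal J(t)$ is pulled back from $S$, so is $\tau$. Its constant term cancels the polar part of $\log\Delta$, which involves only the classes $\mathrm{ch}_l(T_S)$ with $l\ge2$.

Adjoin $\epsilon$ to $\Lambda$, with $\epsilon^2=0$ and $\Psi^k\epsilon=0$ for $k\ge2$. Then $\mathcal J(t+\epsilon\phi)=\mathcal J(t)+\epsilon L\phi$. Hence the columns of $L$ lie in $\mathcal T$ at $q=1$, and in the span of $\Delta_\zeta\Psi^k(\mathcal T)$ at $q=\zeta$. Modulo $\Lambda_+$ each of these spaces consists of all power series. So the columns of $L$ form a basis of both.
\end{proof}

All the operators in this proposition commute with $\iota$. Moreover $L$, $L_H$ and $\Delta$ commute with multiplication by even classes pulled back from the Albanese variety of $Y$. Hence $R$ commutes with multiplication by $H^1(S)\otimes H^1(C)$.

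Let $\theta_j=s_j\partial_{s_j}$, and let $\sigma_j=q^{\theta_j}$ be the substitution $s_j\mapsto qs_j$. Define commuting difference operators and their values at $q=1$ by
\[\bA_j=L^{-1}\sigma_jL=A_j(q)\,\sigma_j,\qquad a_j=A_j(1).\]
Write $\nabla_j=\theta_j+z^{-1}C_j$, where $C_j=(\theta_j\tau)\star_\tau$.

\begin{lem}\label{diff}
The matrix $A_j$ has entries in $\zz[q][[Q,s]]$. At $q=1$ we have
\begin{equation}\label{exp}
\bA_j=R^{-1}\exp(-z\nabla_j)\,R,
\end{equation}
and for $\zeta$ of prime order $p$ we have
\begin{equation}\label{frob}
\bA_j^p\big|_{q=\zeta}=R_\zeta(\zeta)^{-1}\,\Psi_p(a_j)\,R_\zeta(\zeta).
\end{equation}
Modulo $\Lambda_+$, both $(1-a_j)/s_j$ and $C_j/s_j$ are multiplication by $\phi_j$.
\end{lem}

\begin{proof}
By (\ref{fund}) and Proposition~\ref{adelic}(i), we have $L^{-1}q^{c\theta_j}L=R^{-1}\exp(-cz\nabla_j)R$ for every $c\in\qq$, and this is regular at $q=1$. Near a root of unity of order $k$, the operator $\sigma_j$ multiplies $s_j^k$ by $q^k=(q^{k^2})^{1/k}$. So Proposition~\ref{adelic}(ii) and the case $c=1/k$ show that $A_j$ is regular there. The case $c=1$ gives (\ref{exp}) and (\ref{frob}). Thus each coefficient of $A_j$ is a polynomial in $q$. It is integral, because the expansion of $L$ at $q=0$ is.

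Finally, $A_j=1$ for $s_j=0$, and $L=1+t/(1-q)+O(s^2)$ for $Q=0$. This gives the statement about $a_j$. Since $R$ is a multiplication operator modulo $\Lambda_+$, the statement about $C_j$ follows from (\ref{exp}).
\end{proof}

In particular, the $s_j$ are formal coordinates on $H^+(S)$. So the substitution $\cO_S\to\Lambda$ is injective, and $U$ is a linear combination of the $C_j$ over the fraction field of $\Lambda$.

We now choose the field $F$. Let $\Gamma$ be the group of exponents of monomials in $Q$ and $s$. Fix an injective homomorphism $v:\Gamma\to\mathbb R$ which is positive on the $s_j$ and close to an ample class on the $Q^\beta$. For a number field $k$, let $F$ be the field of series $\sum_{\lambda\in\Gamma}c_\lambda x^\lambda$, with $c_\lambda\in k$ and with finitely many terms below each value of $v$. Let $\cR_l\subset F$ be the ring of series whose coefficients lie in $\cO_k[1/l]$, and put
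\[K=\bigcup_l\cR_l.\]
Inversion and Newton's iteration introduce only finitely many primes into the denominators. So $K$ is a henselian field. It is dense in $F$, and hence algebraically closed in $F$. Every finite extension of $F$ is contained in a field of the same kind, obtained by enlarging $k$ and replacing $\Gamma$ by $\frac1n\Gamma$. We may thus assume that $F$ contains the eigenvalues of $U$.

We use $R$ to identify the quantum connection with $\cK\otimes F[[z]]=\cK\otimes F[[q-1]]$. Let $\Pi$ be the projector onto $\widetilde M$, and let $e$ be its value at $q=1$.

\begin{lem}\label{lattice}
The image of $e$ is a simultaneous generalized eigenspace of the $a_j$, with eigenvalues $\chi_j\in K$. The matrix $\Pi$ has entries in $K[[q-1]]$. There is a $K[[q-1]]$-lattice in $\Pi(\cK\otimes K((q-1)))$ which is preserved by the $\bA_j$, and on which $\bA_j\equiv\chi_j$ modulo $q-1$.
\end{lem}

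\begin{proof}
The operators $D=\nabla+u/z$ and $D_j=\nabla_j-\theta_j(u)/z$ act on $\widetilde M[z^{-1}]$ and commute. Choose a $D$-stable lattice $M'$ such that no two eigenvalues of the residue $\rho$ differ by a nonzero integer. If $D_j$ had a pole of order $n>0$ on $M'$, with leading coefficient $P$, then $[\rho,P]=nP$, which is impossible. So $D_j$ preserves $M'$.

It follows that $C_j-\theta_j(u)$ is nilpotent on $\widetilde M/z\widetilde M$. As $U$ is a combination of the $C_j$, this space is a full simultaneous generalized eigenspace of the $C_j$. The eigenvalues of $C_j$ have positive valuation, so the same holds for the $a_j=\exp(-C_j)$. The eigenvalues $\chi_j=e^{-\theta_j(u)}$ are algebraic over $K$, and so lie in $K$. Hence $e$ is a polynomial in the $a_j$ over $K$. By (\ref{exp}), the operator $\bA_j=\exp(-\theta_j(u)-zD_j)$ preserves $M'$ and acts on $M'/zM'$ by $\chi_j$.

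An idempotent which lifts $e$ and commutes with the $\bA_j$ is unique, to any finite order. Indeed, the leading coefficient $P$ of the difference of two of them satisfies $eP+Pe=P$. It also commutes with the $a_j$, hence with $e$, and so it vanishes. Thus each Taylor coefficient of $\Pi$ is the unique solution of a linear system over $K$.

Finally, take the span of $\Pi(\cK\otimes K[[q-1]])$ under all words in the operators $(\bA_j-\chi_j)/(q-1)$. It is contained in $z^{-n}M'$ for some $n$, so it is a lattice, and it has the required property.
\end{proof}

Let $\nn$ be the ideal generated by the $e(a_j-\chi_j)$ in the algebra $eK[a_1,\ldots,a_r]$. Then $N\in\nn\otimes F$. The condition of annihilating multiplication by $H^1(S)\otimes H^1(C)$ is linear and defined over $K$. So, by the hypotheses of the theorem, some element of $\nn^w$ satisfies this condition and is nonzero on $V$. Multiply it by the projector $(1-\iota)/2$ onto $V$, and by a suitable monomial. We obtain an operator
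\[B=B_0+(\text{terms of positive valuation}),\qquad 0\neq B_0\in\mathrm{End}(V\otimes k).\]
Write $B_0=\sum_iB_{0,i}$, where $B_{0,i}$ raises the cohomological degree by $2i$. Since $B$ commutes with the $(1-a_j)/s_j$, each $B_{0,i}$ commutes with multiplication by $H^+(S)$. Furthermore, $B_0$ kills $H^1(S)\otimes H^1(C)$, and by Poincar\'e duality its image has no component in $H^{2m-1}(S)\otimes H^1(C)$. Therefore
\begin{equation}\label{upper}
B_{0,i}=0\qquad\text{for } i>m-3.
\end{equation}

The opposite bound comes from arithmetic. Let $p$ be a large prime which splits completely in $k$, let $\zeta$ have order $p$, and put $\pi=\zeta-1$. Recall that $p$ is a unit times $\pi^{p-1}$. Extend $\Psi_p$ to matrices over $F$ by $x^\lambda\mapsto x^{p\lambda}$, acting trivially on $k$. For such a matrix $G$, put
\[\widehat G=R_\zeta(\zeta)^{-1}\,\Psi_p(G)\,R_\zeta(\zeta).\]
This is a ring homomorphism, and $\widehat\iota=\iota$. Divisibility by $\pi$ will always be meant coefficient by coefficient, at the primes above $p$.

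\begin{lem}\label{divis}
There is a constant $c$ such that $\widehat B$ is divisible by $\pi^{wp-c}$ for all large $p$. If $\Pi_n$ is the Taylor polynomial of $\Pi$ modulo $(q-1)^n$, then $\widehat e\equiv\Pi_n(\zeta)$ modulo $\pi^n$ for $p$ large in terms of $n$.
\end{lem}

\begin{proof}
Choose $l$ so that the finitely many elements of $K$ used below lie in $\cR=\cR_l$, and so that $l$ is divisible by the denominators of $\Gamma$. For $p\nmid l$, the substitution $q=\zeta$ maps $\cR[[q-1]]$ to the $\pi$-adic completion of $\cR[\zeta]$. It is compatible with the $\sigma_j$, which now satisfy $\sigma_j^p=1$ and $\sigma_j\equiv1$ modulo $\pi$.

By (\ref{frob}) we have $\widehat a_j=\bA_j^p$. This matrix is integral and congruent to $a_j^p$ modulo $\pi$. For $f\in\cR$, the element $\Psi_p(f)$ is fixed by the $\sigma_j$ and congruent to $f^p$. So if $G$ is a polynomial in the $a_j$ over $\cR$, then $\widehat G$ is integral, commutes with the $\bA_j$, and is congruent to $G^p$ modulo $\pi$. In particular, $\widehat e$ is an idempotent lifting $e$. The uniqueness argument in Lemma~\ref{lattice} now gives the second statement.

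For the first, take a basis of the lattice of Lemma~\ref{lattice} together with a basis of $(1-\Pi)(\cK\otimes K[[q-1]])$. Truncating at a high order in $q-1$, we get a basis of the same total lattice consisting of Laurent polynomials. After enlarging $l$, the $\bA_j$ have matrices over $\cR[[q-1]]$ in this basis. At $q=1$ they are block diagonal. The first block is the scalar $\chi_j$, and the second is $a_j$ on the kernel of $e$.

Put $q=\zeta$ in this new basis. As before, $\widehat e$ is integral, and modulo $\pi$ it is the projector onto the first block. On the image of $\widehat e$ we therefore have $\chi_j^{-1}\bA_j=1+\pi P$, for some $\zz[\zeta]$-linear operator $P$. Since $(1+\pi P)^p\equiv1$ modulo $\pi^p$, it follows that on this image
\[\widehat a_j=\bA_j^p\equiv\prod_{i=0}^{p-1}\sigma_j^i(\chi_j)\pmod{\pi^p}.\]
The operator $\widehat e\,(\widehat a_j-\Psi_p(\chi_j))$ has trace zero, and the rank of $e$ is prime to $p$. So the scalar on the right is congruent to $\Psi_p(\chi_j)$ modulo $\pi^p$.

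We have shown that in the new basis the homomorphism $G\mapsto\widehat G$ sends the generators of $\nn$ to multiples of $\pi^p$. Hence it sends $B$ to a multiple of $\pi^{wp}$, up to the factor $(1-\iota)/2$. Returning to the basis of $\cK$ costs a power of $\pi$ which does not depend on $p$.
\end{proof}

Choose $\epsilon>0$ such that all terms of $B-B_0$ and of $L-1$ have valuation at least $\epsilon$. Modulo terms of valuation at least $p\epsilon$, we have $\Psi_p(L)=1$ and $\Psi_p(B)=\sum p^iB_{0,i}$. The $B_{0,i}$ commute with $\Delta_\zeta$. So, modulo such terms,
\begin{equation}\label{window}
\widehat B=\sum_ip^i\,L(\zeta)^{-1}B_{0,i}\,L(\zeta).
\end{equation}
Compare the constant term with Lemma~\ref{divis}. If $B_{0,i}\neq0$, then $i(p-1)\ge wp-c$ for infinitely many $p$, and so $i\ge w$. Together with (\ref{upper}) this proves that $w\le m-3$.

Now assume that $w=m-3$. Then $B_0=B_{0,w}$, and the image of $B_0$ lies in $H^{2m-3}(S)\otimes H^1(C)$. Put $P=L^{-1}B_0L$. For a fixed rational function of $q$ and large $p$, the $\pi$-adic order of its value at $\zeta$ is its order at $q=1$. So (\ref{window}) and Lemma~\ref{divis} show that every coefficient of $P$ has order at least $w-c$ at $q=1$. Thus $P$ is a matrix over $F((q-1))$.

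Since $\widehat e\widehat B=\widehat B$, the matrix $(1-\Pi_n(\zeta))\widehat B$ is divisible by $\pi^{wp-c+n}$. The matrix $\Pi_n$ does not depend on $p$. So for large $p$ any fixed coefficient of this product can be computed from (\ref{window}). Hence $(1-\Pi_n)P$ has order at least $w-c+n$. Letting $n$ grow, we get $\Pi P=P$.

In the cohomological frame, $P$ becomes $L_H^{-1}B_0L_H$. This is a series in $z^{-1}$ with a pole of finite order at $z=0$, so it is a polynomial in $z^{-1}$. Its value at $z=\infty$ is $B_0$, and it has the same rank as $B_0$. By (\ref{fund}) we have $[\nabla,P]=wP$. So the image of $P$ is a nonzero $\nabla$-stable subspace of $V\otimes F(z)$, contained in $M^-[z^{-1}]\otimes H^1(C)$.

On this subspace, $\nabla+u/z$ is a connection on $\mathbb G_m$ with regular singularities at $0$ and at $\infty$. Such a connection is isomorphic to one with constant coefficients, so its exponents at the two ends agree modulo $\zz$. At $\infty$ they are the eigenvalues of $\mu$ on the image of $B_0$, and these are all $(m-3)/2$. This completes the proof of Theorem~\ref{bound}.

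\section{Products of Threefolds}

Call a factor $M$ \emph{special} if it satisfies the following conditions.
\begin{itemize}
\item[(a)] $M$ is regular, and no exponent of $M^-$ lies in $\frac12+\zz$.
\item[(b)] $N\neq0$ on $M^-/zM^-$.
\item[(c)] Every odd endomorphism $h$ of $M$ with $[\nabla,h]=\frac12h$ satisfies $Nh=0$ on $M/zM$.
\end{itemize}
These conditions refer only to the $\zz/2$-graded module $M$ and the operator $\nabla$. They are unaffected by extension of $F$. For (c) this is because the solutions of a regular singular equation are determined by a finite linear system. Let $n(S)$ be the number of special factors of $S$.

\begin{prop}\label{count}
The number $n(S)$ is a birational invariant of smooth projective sixfolds. It is even if $S$ is ruled.
\end{prop}

\begin{proof}
Cup product with a class in $H^1$ preserves each factor and satisfies $[\nabla,h]=\frac12h$. So Theorem~\ref{bound}, with $w=1$, shows that $n(Z)=0$ whenever $\dim Z\le4$.

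Let $S'$ be the blow-up of $S$ along a smooth center $Z$ of codimension $r\ge2$. The main theorem of \cite{I} says the following. After an extension of the Novikov ring and an invertible formal change of parameters, the quantum connection of $S'$ is isomorphic to the direct sum of that of $S$ and $r-1$ copies of that of $Z$. The isomorphism preserves parity and is regular and invertible at $z=0$.

The summands have independent parameters. In particular their coordinates along the unit are independent, so they have no common eigenvalue. Moreover, the rings $\cO_{S'}$, $\cO_S$ and $\cO_Z$ map injectively to the extended ring. Indeed, the part of lowest degree in the Novikov variables of $S$ involves only finitely many $\beta$, and the functions $e^{\beta\cdot\tau}$ are linearly independent over polynomials. Hence
\[n(S')=n(S)+(r-1)\,n(Z).\]
The first statement now follows from weak factorization \cite{AKMW}.

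By \cite{IK}, the quantum connection of $Z\times\pp^1$ decomposes in the same sense into two copies of that of $Z$. So $n(Z\times\pp^1)=2n(Z)$.
\end{proof}

Let $X$ be a del Pezzo threefold of degree $3$, $2$ or $1$, with $c_1(X)=2H$. In the three cases put
\[(\kappa,\alpha)=(27,\tfrac13),\ (64,\tfrac14),\ (432,\tfrac16),\qquad
\delta=3-4\alpha=\tfrac53,\ 2,\ \tfrac73 .\]
At $\tau=0$, let $D=zQ\partial_Q+H\star$. The sections $D^j1$, for $0\le j\le3$, form a basis of the even cohomology, and
\begin{equation}\label{ode}
D^41=\kappa Q\,(D+\alpha z)(D+(1-\alpha)z)\,1
\end{equation}
(see \cite{Pr} or \cite{CCGK}). The odd cohomology is $H^3(X)\neq0$, and $H\star$ and $\mu$ both vanish on it. So the eigenvalues of $U=2H\star$ are $0$ and $\pm2\sqrt{\kappa Q}$.

\begin{lem}\label{normal}
At $\tau=0$, the even part of the summand with eigenvalue $0$ has a basis $\xi_0,\xi_1$ such that
\[\nabla\xi_0=-\tfrac\delta2\,\xi_0+(\delta-1)z^{-1}\xi_1,\qquad\nabla\xi_1=\tfrac\delta2\,\xi_1 .\]
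Modulo $z$, the vector $\xi_0$ is the component of the unit.
\end{lem}

\begin{proof}
For $\gamma=\alpha$ and $\gamma=1-\alpha$, the scalar equation (\ref{ode}) has a formal solution $I_\gamma\in Q^{-\gamma}(1+(z^2/Q)\,\qq[[z^2/Q]])$. Define a linear form by $f_\gamma(D^j1)=(zQ\partial_Q)^jI_\gamma$. We have $\nabla+2z^{-1}D=z\partial_z+2Q\partial_Q+\mu$. So the homogeneity of $I_\gamma$ gives
\[f_\gamma\nabla=(z\partial_z+2\gamma-\tfrac32)f_\gamma.\]
Thus $f=(Q^\alpha f_\alpha,\ z^{-1}Q^{1-\alpha}f_{1-\alpha})$ is a morphism to the connection $z\partial_z+\mathrm{diag}(-\frac\delta2,\frac\delta2)$. It vanishes on the summands with nonzero eigenvalue.

Let $\xi_0=(1,z^{-1})$ and $\xi_1=(0,1)$. The image of $f$ lies in the lattice spanned by these vectors. Modulo $z$ times this lattice, we have $f(1)=\xi_0$ and $f(D1)=(2\alpha-1)\xi_1$. So $f$ identifies our summand with this lattice.
\end{proof}

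We now deform $\tau$ in all directions, including the odd ones. We work over $k[[t]]$, where $k$ is the algebraic closure of the field generated by the Novikov variables and $t$ denotes all the coordinates of $\tau$. Koszul signs are understood. The following construction will be applied both to $X$ and to $X\times X'$.

The summand with eigenvalue $0$ at $t=0$ extends to a summand over $k[[t,z]]$. Suppose that at $t=0$ it has a basis $(\xi_b)$ in which $\nabla=z\partial_z+\mu-z^{-1}U_0$, where $\mu$ is diagonal and $\xi_0$ reduces to the component of the unit. This basis has a unique extension in which
\[\nabla_a=\partial_{t_a}+z^{-1}\partial_{t_a}W(t),\qquad\nabla=z\partial_z+\mu-z^{-1}U(t),\]
with $W(0)=0$. It is obtained by Birkhoff factorization of the solution of the equations in the $t$-directions (see \cite{HM}). Here and below, $\mu$ and $U$ denote the matrices in this basis. Flatness gives
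\begin{equation}\label{flat}
U=U_0+W+[W,\mu].
\end{equation}

Write $W\xi_0=\sum w_b\xi_b$. Modulo $z$, the summand is a free module with generator $\xi_0$ over a direct factor of the quantum cohomology algebra. Hence $t\mapsto w$ is a submersion, and a vector field which kills $w$ also kills $W$. So $W$ is a power series in the $w_b$. The matrix $W_b=\partial W/\partial w_b$ is the unique element of the algebra which maps $\xi_0$ to $\xi_b$. In particular the $W_b$ supercommute, $W_0=1$, and $U$ is a linear combination of the $W_b$.

For $X$ we take the basis of Lemma~\ref{normal} together with a basis of $H^3(X)$. We assign the \emph{degrees} $0$, $\frac12$ and $1$ to $\xi_0$, $H^3(X)$ and $\xi_1$. Give $w_b$ the weight $1-\deg\xi_b$, and give a constant matrix which raises degrees by $j$ the weight $j$. We say that a series has weight $\ge c$ if all its terms do.

\begin{lem}\label{weight}
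For $X$, the series $W$ has weight $\ge1$.
\end{lem}

\begin{proof}
Let $N_1$ be the matrix which maps $\xi_0$ to $\xi_1$ and kills the other basis vectors. On the $w_1$-axis, (\ref{flat}) gives $U\xi_0=(1-\delta)(1+w_1)\xi_1$, and so $U=(1-\delta)(1+w_1)W_1$. Differentiating (\ref{flat}), we get
\[(1-\delta)(1+w_1)\,\partial_{w_1}W_1=\delta W_1+[W_1,\mu],\qquad W_1(0)=N_1.\]
The unique solution is $W_1=N_1$. So $W=w_0+w_1N_1$ modulo the odd coordinates.

By parity, a term of weight less than $1$ can now be of only two kinds. Either it is linear in the odd coordinates and lowers degrees by $\frac12$, or it is quadratic in them and maps $\xi_1$ to $\xi_0$. Let $\xi_b$ and $\xi_c$ be odd. We have
\[W_b\xi_1=W_1\xi_b,\qquad W_1W_b\xi_c=W_bW_1\xi_c .\]
Modulo the odd coordinates, these equations say that $W_b\xi_1=0$ and that $W_b\xi_c$ is a multiple of $\xi_1$. This excludes the first kind. It follows that the $\xi_0$-component of $W_1\xi_b$ has no term linear in the odd coordinates. By the first equation, neither has that of $W_b\xi_1$. This excludes the second kind.
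\end{proof}

Let $X'$ be a second del Pezzo threefold of degree at most $3$. The product formula \cite{B} says that the Gromov--Witten classes of $X\times X'$ are the cup products of those of $X$ and $X'$. Consequently, along the submanifold of parameters $\tau\otimes1+1\otimes\tau'$, the quantum product and the quantum connection of $X\times X'$ are the tensor products of those of the two threefolds (see \cite{Ka}).

At $t=0$ there are nine distinct eigenvalues. The summand with eigenvalue $0$ is the tensor product of the two summands considered above. We give it the basis $\xi_{ab}=\xi_a\otimes\xi'_b$, with $\deg\xi_{ab}=\deg\xi_a+\deg\xi'_b$, and define weights by the same rule as before.

\begin{lem}\label{weight2}
For $X\times X'$, the series $W$ has weight $\ge1$.
\end{lem}

\begin{proof}
Let $J$ be the ideal generated by the $w_{ab}$ with $a\neq0$ and $b\neq0$. Along the submanifold above, the extended basis is the tensor product of the extended bases, by uniqueness. So this submanifold maps submersively onto the zero locus of $J$. There, $W$ is the sum of the two series of Lemma~\ref{weight}, each acting on its own tensor factor. Thus the claim holds modulo $J$.

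Assume that it holds modulo $J^i$. Then $W_{a0}W_{0b}$ has weight $\ge\deg\xi_{ab}$ modulo $J^i$. We have
\[W_{a0}W_{0b}=\sum_{c,d}m_{ab}^{cd}\,W_{cd},\qquad\text{where}\quad W_{a0}W_{0b}\,\xi_{00}=\sum_{c,d}m_{ab}^{cd}\,\xi_{cd}.\]
Modulo $J^i$, the entry $m^{cd}_{ab}$ has weight $\ge\deg\xi_{ab}-\deg\xi_{cd}$. Modulo $J$ the matrix $(m_{ab}^{cd})$ is the identity, so the entries of its inverse satisfy the same bound. Hence $W_{cd}=\partial W/\partial w_{cd}$ has weight $\ge\deg\xi_{cd}$ modulo $J^i$, for all $c$ and $d$. So $W$ has weight $\ge1$ modulo $J^{i+1}$.
\end{proof}

\begin{prop}\label{odd}
If the degrees of $X$ and $X'$ are not $1$ and $3$, then $n(X\times X')$ is odd.
\end{prop}

\begin{proof}
Set the odd coordinates equal to zero. The ring $\cO_{X\times X'}$ embeds in the resulting power series ring, so we may compute the factors over it. An automorphism of $k$ which changes the signs of $\sqrt Q$ and $\sqrt{Q'}$ interchanges the eight nonzero eigenvalues at $t=0$ in pairs. So together they contribute an even number of special factors. We show that the remaining summand $M$ is a single special factor.

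The matrices $W_{ab}$ do not depend on $w_{00}$, and all other even coordinates have weight $\le0$. So by Lemma~\ref{weight2}, the matrix $W_{ab}$ raises degrees by at least $\deg\xi_{ab}$. Hence $U=u+N$, where $u$ is a scalar and $N$ raises degrees by at least $1$. In particular $M$ is a single factor.

In the basis $z^{-\lfloor\deg\xi_{ab}\rfloor}\xi_{ab}$, the operator $\nabla+u/z$ has no pole, and its residue is triangular. So $M$ is regular, and its exponents are the eigenvalues of $\mu$ modulo $\zz$. On $M^-$ they are $\pm\delta/2$ and $\pm\delta'/2$, which proves (a). Condition (b) holds at $t=0$, by Lemma~\ref{normal}, and hence generically.

To prove (c), put $\nu=(\delta-1)/2$ and $\nu'=(\delta'-1)/2$. These numbers lie in $\{\frac13,\frac12,\frac23\}$. Up to an additive constant we have $\mu=\deg+\lambda$, where
\[\lambda\,\xi_{ab}=(2\nu\deg\xi_a+2\nu'\deg\xi_b')\,\xi_{ab}.\]
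Let $h=\sum z^ih_{ij}$ be a nonzero odd endomorphism with $[\nabla,h]=\frac12h$. Here $i\ge0$, and $h_{ij}$ raises degrees by $j\in\frac12+\zz$. Among the nonzero $h_{ij}$, choose one with $i+j$ minimal, and then with $j$ minimal. The term $z^{-1}[N,h]$ does not contribute to the corresponding component of the equation, which therefore reads
\begin{equation}\label{lead}
(i+j-\tfrac12)\,h_{ij}+[\lambda,h_{ij}]=0 .
\end{equation}

If $\nu\neq\nu'$, we may assume that $\nu'=\frac12$. The eigenvalues of $\mathrm{ad}\,\lambda$ on odd matrices are of the form $x\nu+y\nu'$, with $x,y\in\zz$, $|x|\le2$ and $x+y$ odd. None of these is an integer, so no such $h$ exists.

If $\nu=\nu'$, then (\ref{lead}) says that $i+j-\frac12+2\nu j=0$. This forces $j<0$, and then $i+j\ge\frac32$. By minimality, $h$ raises degrees by at least $\frac32$ modulo $z$. So $Nh$ raises degrees by at least $\frac52$. All degrees lie between $0$ and $2$, and so $Nh=0$.
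\end{proof}

\begin{them}\label{main}
Let $X$ and $X'$ be del Pezzo threefolds of degrees $d,d'\le3$, with $\{d,d'\}\neq\{1,3\}$. Then $X\times X'$ is not ruled. In particular, the product of two smooth complex cubic threefolds is never rational.
\end{them}

\begin{proof}
Combine Propositions~\ref{count} and~\ref{odd}.
\end{proof}

\end{document}
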